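# The sharp threshold for exact controllability of the Euler equations by a finite-dimensional force

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shirikyan proved that if the initial state, the prescribed force and a finite-dimensional control space for the 2D Euler equations have regularity $C^s$, then the attainable set contains no ball of $C^{s+\gamma}$ for $\gamma<1$. We show that this statement holds if and only if $\gamma\le4$. In dimension $d$ the threshold is $5d/2-1$. Above it, we construct an arbitrarily small prescribed force for which the Euler equations are globally exactly controllable by finitely many Fourier modes. Without a prescribed force, we prove non-controllability in $C^r$ for all $r<2ds-1$.

## 1. Results

On the torus $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, $d\ge2$, consider
$$
\dot u+u\cdot\nabla u+\nabla p=h+\eta,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{1.1}
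$$
The force $h$ is prescribed. The control $\eta$ belongs to $L^1(0,T;E)$, where $E$ is a finite-dimensional space of vector fields. The subscript "div" denotes spaces of divergence-free fields.

**Known results.** For suitable $E$, the system is approximately controllable and exactly controllable in finite-dimensional projections. This is due to Agrachev and Sarychev [AS] for $d=2$ and to Nersisyan [N] for $d=3$. Exact controllability is known with infinite-dimensional boundary controls [C, G]. For finite-dimensional $E$, the best results on exact controllability that we know of are both negative.

* Shirikyan [S, Theorem 3.2]: let $d=2$, let $s>2$ be a non-integer, and let $u_0\in C^s_{\rm div}$, $h\in L^1(0,T;C^s)$, $E\subset C^s$. Then the set attainable at time $T$ contains no ball of $C^{s+\gamma}_{\rm div}$ for $0\le\gamma<1$.
* Nersisyan [N, Theorem 7.1]: for $d=3$ and mean-zero data of regularity $H^k$, $k\ge4$, the union of the attainable sets over all times contains no ball of $H^{k+\gamma}_{\rm div}$ for $\gamma<2$.

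**New results.** Throughout the paper,
$$
s>1+\frac d2,\qquad \gamma_d=\frac{5d}{2}-1.
$$
To treat Hölder and Sobolev data together, we use the Besov space $X^s=B^s_{2,\infty}(\mathbb T^d)$, which contains both $C^s$ and $H^s$. A solution on $[0,T]$ is required to be bounded in $X^s$ and continuous in $L^2$. It is unique when it exists. As in [S], vector-valued $L^1$ spaces are Bochner spaces.

**Theorem 1.** *Let $u_0\in X^s_{\rm div}$ and $h\in L^1_{\rm loc}([0,\infty);X^s)$, and let $E\subset X^s$ be finite-dimensional. Let $\mathcal A$ be the set of all values $u(T)$ of solutions of (1.1), over all $T>0$ and $\eta\in L^1(0,T;E)$. Assume that either*

*(a) $0<r\le s+\gamma_d$, or*

*(b) $0<r<2ds-1$, and $h$ takes values in a finite-dimensional space (for instance $h=0$).*

*Then $\mathcal A\cap C^r_{\rm div}$ is meagre in $C^r_{\rm div}$, and $\mathcal A\cap H^r_{\rm div}$ is meagre in $H^r_{\rm div}$. In particular, $\mathcal A$ contains no ball of either space.*

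Let $E_*$ be the space of divergence-free trigonometric polynomials, constants included, with frequencies $|k_1|+\dots+|k_d|\le2$.

**Theorem 2.** *Let $r>s+\gamma_d$ and $T>0$. There is a force $h\in C([0,T];C^s\cap H^s)$, of arbitrarily small norm, with the following property. For all $u_0,\hat u\in H^r_{\rm div}$ there is $\eta\in L^1(0,T;E_*)$ such that (1.1) has a solution $u\in C([0,T];H^s)$ with $u(T)=\hat u$.*

The force $h$ does not depend on $u_0$ or $\hat u$. Since $C^{s+\gamma}\subset H^r$ for $r<s+\gamma$, the two theorems give the exact range of Shirikyan's theorem.

**Corollary.** *For every non-integer $s>2$ and every $\gamma\geq 0$, the conclusion of [S, Theorem 3.2] holds for all $u_0,h,E$ if and only if $\gamma\le4$.*

For $d=3$, the range $\gamma<2$ of [N] becomes $\gamma\le13/2$. This is optimal when controls of nonzero mean are allowed. For $d=2$ and $h=0$, part (b) gives the larger range $\gamma<3s-1$. We do not claim that (b) is optimal.

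**Method.** We keep from [S] the idea of combining entropy with Baire's theorem. The new point in Theorem 1 is to describe a control by its iterated integrals on $n$ short intervals, as in Chen–Fliess expansions. These determine the final state up to a single interaction between $\eta$ and $h$. That interaction is linear in the second primitive of $\eta$, and its $n$-th entropy number at frequency $N$ is of order $N^{1-s}n^{-5/2}$. Taking $n\approx N^d$ gives $\gamma_d$. In Theorem 2 we use the same interaction to steer the fluid.

The borrowed tools are Bona–Smith smoothing [BS], Aubin–Nitsche duality, Maurey's sampling argument [P], saturation [AS, GHM], and an iteration over frequencies in the spirit of Lebeau and Robbiano [LR].

## 2. Notation and standard estimates

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$ with normalised measure. Let $P_\lambda$ be the projection onto frequencies $|k|\le\lambda$. The norm of $X^\sigma$ is
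$$
\|f\|_\sigma=\|P_1f\|+\sup_{j\ge0}2^{j\sigma}\|(P_{2^{j+1}}-P_{2^j})f\|.
$$
The symbol $O_\sigma(A)$ denotes a field whose $X^\sigma$ norm is at most $CA$.

Let $\Pi$ be the Leray projection, which fixes constants. For divergence-free fields put
$$
B(f,g)=\Pi(f\cdot\nabla g),\qquad Q(f,g)=B(f,g)+B(g,f).
$$
Applying $\Pi$, we may assume that $h$ and the elements of $E$ are divergence-free. The equation becomes $\dot u+B(u,u)=h+\eta$.

We use the periodic versions of the following standard facts; see [BCD, Chapters 2, 3, 7].

*Products.* For $\sigma>0$,
$$
\|fg\|_\sigma\le C\|f\|_\sigma\|g\|_{L^\infty}+C\min\bigl(\|f\|_{L^\infty}\|g\|_\sigma,\ \|f\|\,\|g\|_{C^\sigma}\bigr). \tag{2.1}
$$
Also, $\|fg\|_\sigma\le C\|f\|_{\sigma'}\|g\|_\sigma$ if $\sigma'>d/2$ and $-\sigma'<\sigma\le\sigma'$. Writing $B$ in divergence form, we get
$$
\begin{aligned}
\|B(f,g)\|_\sigma&\le C(\|f\|_s\|g\|_{\sigma+1}+\|f\|_{\sigma+1}\|g\|_s)\quad(\sigma\ge s-1),\\
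\|B(f,g)\|_{s-2}&\le C\|f\|_{s-1}\|g\|_{s-1},\\
\|B(f,g)\|_{s-3}+\|B(g,f)\|_{s-3}&\le C\|f\|_s\|g\|_{s-2}.
\end{aligned} \tag{2.2}
$$

*Transport.* If $b$ is divergence-free and bounded in $X^s$, the propagator of $\partial_t+b\cdot\nabla$ is bounded on $X^\sigma$ for $-1<\sigma\le s$.

*Euler equations.* For $\sigma>1+d/2$, the equation $\dot v+B(v,v)=f$ is locally well posed in $H^\sigma$. Solutions continue as long as $\|\nabla v\|_{L^\infty}$ is bounded, and
$$
\|v(t)\|_{H^\sigma}\le C\Bigl(\|v(0)\|_{H^\sigma}+\int_0^t\|f\|_{H^\sigma}\Bigr)\exp\Bigl(C\int_0^t\|\nabla v\|_{L^\infty}\Bigr). \tag{2.3}
$$
The same a priori estimate holds in $X^\sigma$. In either norm, the lifespan is therefore at least a constant divided by the norm of the data.

Let $U_b(t,t')$ be the propagator of $\dot w+Q(b,w)=0$. We have
$$
\partial_{t'}U_b(t,t')f=U_b(t,t')Q(b(t'),f),\qquad B(u,u)-B(v,v)=Q\bigl(\tfrac{u+v}2,u-v\bigr).
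$$
The adjoint equation is $\dot g+L_bg=0$, where $L_bg=\Pi(b\cdot\nabla g+\sum_jb_j\nabla g_j)$.

**Lemma 3.** *(i) If $b$ is bounded in $X^s$, then $U_b$ is bounded on $X^\sigma_{\rm div}$ for $-1<\sigma\le s-1$, and the adjoint propagator is bounded on $X^s_{\rm div}$. The bounds depend on $b$ only through $\sup\|b\|_s$ and the length of the time interval.*

*(ii) Suppose that $\|\nabla^{j+1}b\|_{L^\infty}\le AN^j$ for $0\le j\le k$, and let $1<p<\infty$. Then both propagators are bounded by $Ce^{CA|t-t'|}$ in the norm $\sum_{j\le k}N^{-j}\|\nabla^j\cdot\|_{L^p}$.*

*Proof.* Since $\operatorname{div}(b\cdot\nabla w)=\operatorname{div}(w\cdot\nabla b)$, we have
$$
Q(b,w)=b\cdot\nabla w+(2\Pi-1)(w\cdot\nabla b),
$$
$$
L_bg=b\cdot\nabla g-(1-\Pi)(g\cdot\nabla b)-\Pi\sum_jg_j\nabla b_j.
$$
The first formula and the product and transport estimates give (i) for $U_b$. In each of the last two terms of $L_bg$, the divergence and the curl are bilinear in $\nabla b$ and $\nabla g$. Since $X^{s-1}$ is an algebra, these terms are $O_s(\|b\|_s\|g\|_s)$. This completes (i). For (ii), differentiate the equations and use the $L^p$ boundedness of $\Pi$ and Gronwall's inequality. ∎

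## 3. Proof of Theorem 1

### 3.1. Reduction to a covering estimate

Fix an even real function $\varphi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ equal to $1$ for $1/2\le|\xi|\le2$, and let $\Delta_N$ be the Fourier multiplier $\varphi(k/N)$. Let $\mathcal A_R$ be the set of states $u(T)$ reached with
$$
T\le R,\qquad \int_0^T\|\eta\|_s\,dt\le R,\qquad \sup_{[0,T]}\|u\|_s\le R. \tag{3.1}
$$
Then $\mathcal A=\bigcup_{R\in\mathbb N}\mathcal A_R$.

**Proposition 4.** *Assume (a) or (b), and let $R,\delta>0$. For all large $N$, the set $\Delta_N\mathcal A_R$ can be covered by $\exp(\delta N^d)$ closed $L^1$ balls of radius $\delta N^{-r}$.*

*Deduction of Theorem 1.* Let $N=2dL$ with $L$ an integer. Let $x_l$ run over the $L^d$ points of the grid $(2\pi/L)\mathbb Z^d$ in $\mathbb T^d$. The Fejér kernel
$$
\Phi(x)=\prod_{j=1}^d\Bigl(\frac{\sin(Lx_j/2)}{L\sin(x_j/2)}\Bigr)^2
$$
has spectrum in $(-L,L)^d$. It satisfies $\sum_l\Phi(x-x_l)=1$ and $\Phi(x_l-x_{l'})=\delta_{ll'}$. For each choice of signs put
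$$
f=\sum_l\pm\Phi(\cdot-x_l),\qquad \psi=N^{-1}f\cos Nx_1,\qquad \Xi=(-\partial_2\psi,\partial_1\psi,0,\dots,0).
$$
Then $\Delta_N\Xi=\Xi$. By Bernstein's inequality, $\|\Xi\|_{L^\infty}\le C$ and $\|\Xi\|_{C^r}+\|\Xi\|_{H^r}\le CN^r$.

A greedy choice gives $\exp(cN^d)$ sign patterns, any two of which differ in at least a quarter of the places. At most $2^d$ frequencies in $(-L,L)^d$ are congruent modulo $L$. Hence two such patterns satisfy
$$
1\le L^{-d}\sum_l|(f-f')(x_l)|^2\le2^d\|f-f'\|^2\le C\|\Xi-\Xi'\|^2\le C\|\Xi-\Xi'\|_{L^1}.
$$
A ball of $C^r_{\rm div}$ or $H^r_{\rm div}$ with centre $g$ contains all the fields $g+c'N^{-r}\Xi$, for some $c'>0$ independent of $N$. By Proposition 4 with small $\delta$, these fields cannot all lie in the $L^1$ closure of $\mathcal A_R$. Thus each $\mathcal A_R$ meets either space in a nowhere dense set. ∎

### 3.2. Two lemmas

**Lemma 5.** *Assume (3.1). For all large $\lambda$, the Euler solution $v$ with initial state $P_\lambda u_0$ and force $P_\lambda(h+\eta)$ exists on $[0,T]$, and*
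$$
\|v(t)\|_{s+k}\le C_k\lambda^k\qquad(k\ge0). \tag{3.2}
$$
*If $\theta>0$ and $\lambda\ge N^{3/2}$, then*
$$
\|\Delta_N(u-v)(T)\|_{L^1}\le C_\theta N^{1+\theta}\lambda^{-2s}. \tag{3.3}
$$
*The constants and the lower bound on $\lambda$ are uniform over (3.1).*

*Proof.* As long as $\|\nabla(u-v)\|_{L^\infty}\le1$, estimate (2.3) gives (3.2), and the $L^2$ energy estimate gives $\|u-v\|\le C\lambda^{-s}$. Interpolation between $L^2$ and $X^s$ then gives $\|\nabla(u-v)\|_{L^\infty}\le1/2$ for large $\lambda$. This proves the first assertion.

Take a test field $g_T=\Delta_N\Pi g_*$ with $\|g_*\|_{L^\infty}\le1$, so that $\|\nabla^kg_T\|_{L^\infty}\le C_kN^k$. Put $b=(u+v)/2$ and $b^0=P_Nb$. Let $g$ and $g^0$ solve the adjoint equations with coefficients $b$ and $b^0$ respectively, both with value $g_T$ at time $T$.

The Fourier series of $\nabla b$ converges absolutely, so $\|\nabla^{j+1}b^0\|_{L^\infty}\le C_jN^j$. Lemma 3(ii) with large $p$ and the Gagliardo–Nirenberg inequality give $\|g^0\|_{C^\sigma}\le C_{\sigma,\theta}N^{\sigma+\theta}$ for all $\sigma\ge0$. By (2.1),
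$$
\|L_{b-b^0}g^0\|_s\le C\bigl(\|b-b^0\|_sN^{1+\theta}+\|b-b^0\|N^{s+1+\theta}\bigr)\le CN^{1+\theta}.
$$
Lemma 3(i) now gives $\|g-g^0\|_s\le CN^{1+\theta}$. Taking $k\ge3s$, we obtain
$$
\|(1-P_\lambda)g\|\le CN^{1+\theta}\lambda^{-s}+CN^\theta(N/\lambda)^k\le CN^{1+\theta}\lambda^{-s}.
$$
Finally, duality gives
$$
\langle(u-v)(T),g_T\rangle=\langle(1-P_\lambda)u_0,g(0)\rangle+\int_0^T\langle(1-P_\lambda)(h+\eta),g\rangle\,dt.
$$
The data contribute a second factor $\lambda^{-s}$, and (3.3) follows. ∎

The next lemma is a variant of known entropy bounds for convex hulls of smooth curves; compare [SX].

**Lemma 6.** *Let $\mathcal H$ be a Hilbert space, $\kappa\in L^1(0,T;\mathcal H)$ and $m=2^j$. The set*
$$
\Bigl\{\int_0^TZ(t)\kappa(t)\,dt:\ Z\in W^{2,1}(0,T),\ Z(0)=\dot Z(0)=0,\ \|\ddot Z\|_{L^1}\le1\Bigr\}
$$
*can be covered by $e^{Cm}$ balls of radius $CT\|\kappa\|_{L^1}m^{-5/2}$, where $C$ is absolute.*

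*Proof.* By scaling, let $T=\|\kappa\|_{L^1}=1$. Put $\Gamma(t)=\int_t^1(t'-t)\kappa(t')\,dt'$. Then $\int Z\kappa=\int\ddot Z\,\Gamma$ and $\ddot\Gamma=\kappa$.

Take the nested partitions of $[0,1]$ into $2^l$ intervals of equal mass for the measure $(1+\|\kappa\|_{\mathcal H})dt$. Let $\Gamma_l$ be the corresponding piecewise linear interpolants, and let $\Gamma_{-1}=0$. Then $\sup\|\Gamma-\Gamma_l\|_{\mathcal H}\le C4^{-l}$. Hence $\int\ddot Z(\Gamma_l-\Gamma_{l-1})$ lies in the convex hull of $M_l=2^{l+2}$ fixed vectors of norm at most $C4^{-l}$.

A point of this hull is the expectation of a random vertex. Averaging $k$ independent copies and computing the variance shows that the hull is covered by $\binom{M_l+k}{k}$ balls of radius $C4^{-l}k^{-1/2}$. This is Maurey's argument. We choose $k$ as follows.

* For $l\le j$, take $k=2^{j+6(j-l)}$. The radius is $Cm^{-5/2}2^{l-j}$, and the logarithm of the number of balls is at most $C2^l(1+j-l)$.
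* For $j<l\le2j$, take $k=2^{2j-l}$. The radius is $Cm^{-5/2}2^{-3(l-j)/2}$, and the logarithm is at most $C2^{2j-l}(1+l-j)$.

The levels $l>2j$ contribute at most $Cm^{-4}$ in norm. Summing the radii and the logarithms proves the lemma. ∎

### 3.3. Proof of Proposition 4

In case (a) we may take $r=s+\gamma_d$. Since $s>2$, we have $r<2ds-1$ in both cases.

**Step 0: fixing the time and the parameters.** Choose $O(N^{r+1})$ times such that every $T\le R$ has a chosen $T'\le T$ with $\int_{T'}^T(1+\|h\|_s)\le N^{-r-1}$. Then, in $L^2$,
$$
u(T)=u(T')+\int_{T'}^T\eta\,dt+O(N^{-r-1}).
$$
The integral lies in a fixed ball of $E$, which has an $N^{-r-1}$-net of polynomial size. So it suffices to prove the proposition for a fixed $T\le R$, uniformly in $T$.

Let $\varepsilon\in(0,1)$. By density of simple functions, on $[0,R]$ we can write $h=h_0+h_1$, where $h_0$ takes values in a finite-dimensional space $F$ with $E\subset F\subset X^s_{\rm div}$, and $\int_0^R\|h_1\|_s\le\varepsilon$. In case (b) we take $h_1=0$.

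Choose $\theta\in(0,1/4)$ with $1+\theta-2s(d-2\theta)<-r$, and put
$$
n=\lceil N^{d-\theta}\rceil,\qquad\lambda=N^{d-2\theta}.
$$
By Lemma 5 we may replace $u$ by $v$, at the cost of an error $o(N^{-r})$. Fix an integer $M\ge r+6$, and then an integer $K\geq3$ such that $(\lambda/n)^K\le n^{-M}$ for large $N$.

Constants below do not depend on $N,T,\eta$. Those denoted by $C_0$ do not depend on $\varepsilon$ or $F$ either.

**Step 1: the code of a control.** Put $a=h_0+\eta$ and $d\mu=(1+\|a\|_s+\|h_1\|_s)dt$. Divide $[0,T]$ into $n^M$ equal cells. Going from left to right, merge consecutive cells as long as their total mass is at most $1/n$. Each resulting interval $I=[t_-,t_+]$ is either *light*, meaning $\mu(I)\le1/n$, or a single *heavy* cell. Two adjacent intervals have total mass greater than $1/n$, so there are at most $Cn$ intervals.

On $I$ put $z(t)=\int_{t_-}^ta$, with coordinates $z_j$ in a fixed basis of $F$. A *monomial of order $k$* is an expression formed from $k+1$ arguments by $k$ applications of
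$$
\mathcal J(f,g)(t)=\int_{t_-}^tB(f,g)\,dt'.
$$
*Scalar monomials* are defined in the same way, with the ordinary product in place of $B$.

The *code* of $\eta$ consists of the partition and, for each $I$, the values at $t_+$ of all scalar monomials of order less than $K$ in the arguments $1,z_1,z_2,\dots$. These values are bounded, and we round them to multiples of $n^{-M-K}$. The number of codes is at most
$$
\exp(Cn\log n)=\exp(o(N^d)). \tag{3.4}
$$

Fix a code and a control $\bar\eta$ satisfying (3.1) with that code. Let $\bar v,\bar z$ correspond to $\bar\eta$, and let $\eta$ be any other such control. Put
$$
Z(t)=P_\lambda\int_0^t(t-t')(\eta-\bar\eta)(t')\,dt'.
$$
The code records $z(t_+)$ and $\int_Iz$. Summing over the intervals shows that $Z$ and $\dot Z$ are $O_s(n^{-M})$ at all partition points. Hence, on light intervals,
$$
P_\lambda(z-\bar z)=\dot Z+O_s(n^{-M}),\qquad Z=O_s(n^{-2}). \tag{3.5}
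$$

**Step 2: comparison on one interval.** On $I$, let $y$ be the Euler solution with force $P_\lambda(h+\eta)$ and initial value $y(t_-)=v_-:=\bar v(t_-)$. Since $|I|\le1/n$, this solution exists and satisfies (3.2). Define the defect
$$
D_I=y(t_+)-\bar v(t_+).
$$
On a heavy cell, $|I|\le Rn^{-M}$, and the integrated equations give $D_I=O_{s-1}(n^{-M})$.

Now let $I$ be light. With $H(t)=P_\lambda\int_{t_-}^th_1$, we have
$$
y=v_-+P_\lambda z+H-\mathcal J(y,y). \tag{3.6}
$$
Say that $f$ has *size* $A$ if $\sup_I\|f\|_{s+i}\le C_iA\lambda^i$ for all $i\ge0$. Thus $y$ and $v_-$ have size $1$, while $P_\lambda z$ and $H$ have size $1/n$.

Let $\mathcal M$ be a monomial of order $k\le K$, and let $A$ be the product of the sizes of its arguments. By the first line of (2.2), $\mathcal M$ has size $(\lambda/n)^kA$. Moreover,
$$
\sup_I\|\mathcal M\|_{s-j}\le Cn^{-j}A\qquad\text{for }j=0,\dots,\min(k,3). \tag{3.7}
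$$
To see this, write $\mathcal M=\mathcal J(\mathcal M',\mathcal M'')$ and apply (2.2) successively for $j=1,2,3$. The outer integral contributes $1/n$. For $j=2$, one of $\mathcal M',\mathcal M''$ has order at least $1$. For $j=3$, either both have order at least $1$ or one has order at least $2$.

Substitute (3.6) into itself repeatedly. Up to $O_s(n^{-M})$, the function $y$ is a fixed linear combination of monomials of order less than $K$ in $v_-,P_\lambda z,H$. The same formula, with $\bar z$ in place of $z$, gives $\bar v$. Monomials without $z$ cancel in the difference. Thus, by (3.5) and (3.7),
$$
y-\bar v=\dot Z+O_{s-1}(n^{-2})\quad\text{on }I. \tag{3.8}
$$

A monomial without $H$ is a sum of scalar monomials multiplied by fields that are $O_s(\lambda^K)$ and are the same for both controls. Since the codes agree, such monomials contribute $O_s(n^{-M})$ to $D_I$. All remaining monomials contain both $z$ and $H$. By (3.7),
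$$
D_I=O_{s-1}(n^{-3}),\qquad\text{and}\qquad D_I=O_{s-1}(n^{-M})\ \text{ if }h_1=0. \tag{3.9}
$$

More precisely, (3.7) shows that the remaining monomials are $O_{s-3}(n^{-5})$, with two kinds of exceptions: those of order one in $P_\lambda z,H$, and those of order two containing each of $v_-,P_\lambda z,H$ once. The exceptions are linear in $z$. By (3.5), their contribution to $D_I$ is obtained by putting $\dot Z$ in place of $P_\lambda z$, up to $O_{s-2}(n^{-M})$.

We integrate by parts in these terms. The boundary terms are also $O_{s-2}(n^{-M})$, and we write $\simeq$ for equality up to such errors. At order one,
$$
-\int_IQ(\dot Z,H)\,dt\simeq\int_IQ(Z,P_\lambda h_1)\,dt.
$$
At order two, up to the order of the arguments in each $B$, there are two forms. With $\{f,g\}=\{v_-,H\}$, they are
$$
\int_IB(\dot Z,\mathcal J(f,g))\,dt\simeq-\int_IB(Z,B(f,g))\,dt,
$$
$$
\int_IB(f,\mathcal J(\dot Z,g))\,dt\simeq\int_I\Bigl[B(f,B(Z,g))-B\Bigl(\int_t^{t_+}f,\ B(Z,\dot g)\Bigr)\Bigr]dt.
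$$
Since $|I|\le1/n$ and $\int_I\|\dot H\|_s\le1/n$, we conclude that
$$
D_I=\int_I\bigl[Q(Z,P_\lambda h_1)+S_I(t)Z\bigr]dt+O_{s-3}(n^{-5}), \tag{3.10}
$$
where the linear operators $S_I(t)$ satisfy $\int_I\|S_I\|_{X^s\to X^{s-2}}\,dt\le Cn^{-2}$. They depend only on $I,\bar v,h_1,\lambda$, and not on $\eta$.

**Step 3: propagation of the defects.** Put $w=v-y$ on each interval. Then
$$
\dot w+Q\bigl(\tfrac{v+y}2,w\bigr)=0
$$
inside the intervals, $w(0)=0$, and $w$ jumps by $D_I$ at $t_+$. After the last jump it equals $v(T)-\bar v(T)$. By Lemma 3(i),
$$
\sup\|w\|_{s-1}\le C\sum_I\|D_I\|_{s-1}.
$$
In case (b), the right side is $O(n^{1-M})=o(N^{-r})$. One ball per code then suffices, and (3.4) completes the proof of this case.

In case (a) we get $w=O_{s-1}(n^{-2})$, and hence $\dot w=O_{s-2}(n^{-2})$ inside the intervals. Put $\bar U=U_{\bar v}$ and rewrite the equation as
$$
\dot w+Q(\bar v,w)=-Q(y-\bar v,w)-B(w,w).
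$$
In Duhamel's formula, the right side contributes $O_{s-1}(n^{1-M})$ in total from heavy cells. On light intervals it equals $-Q(\dot Z,w)+O_{s-2}(n^{-4})$, by (3.8). Integration by parts gives
$$
\int_I\bar U(T,t)Q(\dot Z,w)\,dt\simeq-\int_I\bar U(T,t)\bigl[Q(\bar v,Q(Z,w))+Q(Z,\dot w)\bigr]dt.
$$
This is $O_{s-3}(n^{-5})$ by (2.2), (3.5) and Lemma 3(i), which applies because $s-3>-1$. Therefore
$$
v(T)-\bar v(T)=\sum_I\bar U(T,t_+)D_I+O_{s-3}(n^{-4}). \tag{3.11}
$$

**Step 4: covering.** Set $\kappa(t)=0$ on heavy cells. On a light interval $I$, set
$$
\kappa(t)f=\Delta_N\bar U(T,t_+)\bigl[Q(f,P_\lambda h_1(t))+S_I(t)f\bigr].
$$
This operator does not depend on $\eta$. By (3.10) and (3.11),
$$
\Bigl\|\Delta_N(v-\bar v)(T)-\int_0^T\kappa(t)Z(t)\,dt\Bigr\|\le Cn^{-4}N^{3-s}\le CN^{-r}N^{2-3d/2+4\theta}=o(N^{-r}).
$$
The bound (3.2) for $\bar v$ does not depend on the splitting of $h$, so neither do the bounds for $\bar U$. Hence
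$$
\int_0^T\|\kappa\|_{X^s\to L^2}\,dt\le C_0\varepsilon N^{1-s}+Cn^{-1}N^{2-s}\le2C_0\varepsilon N^{1-s}
$$
for large $N$.

In a fixed basis $(e_j)$ of $E$ we have $Z=\sum_jZ_jP_\lambda e_j$, with $Z_j(0)=\dot Z_j(0)=0$ and $\|\ddot Z_j\|_{L^1}\le C_0$. Apply Lemma 6 to each coordinate, with $m$ comparable to a small multiple of $\delta N^d$. The possible values of $\int\kappa Z$ are covered by $\exp(\delta N^d/2)$ balls of $L^2$ of radius
$$
C_0\varepsilon\delta^{-5/2}N^{1-s-5d/2}=C_0\varepsilon\delta^{-5/2}N^{-r}.
$$
Choose $\varepsilon$ so that this is at most $\delta N^{-r}/2$, and then take $N$ large. Together with (3.4), this proves Proposition 4, and hence Theorem 1. ∎

## 4. Proof of Theorem 2

It suffices to treat $u_0=0$, with a force vanishing near $t=0$. Indeed, the equation is invariant under the time reversal $u(t)\mapsto-u(-t)$, in which a force $f(t)$ becomes $f(-t)$. If $h$ solves the special case on $[0,T/2]$, then with the force $h(|t-T/2|)$ we can go from $u_0$ to $0$ and then from $0$ to $\hat u$.

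The force will consist of short pulses, each with negligible net effect. A spatially constant control shifts the fluid slightly during a pulse. The cancellation then fails by an amount that we can choose.

### 4.1. Parameters

The parameters in this section are unrelated to those of Section 3. Choose $\theta\in(0,1)$, and then $\beta>0$, so that
$$
\rho:=s+\gamma_d+4\theta<r,\qquad \beta\rho<\theta,\qquad \rho(1+\beta)^2<r. \tag{4.1}
$$
Since $\rho>3d$, we have $d\beta<\theta$ and $4\beta<\theta$. Fix integers $K\ge2r+1$ and $m\ge4r/\beta$. For a large $N_0$, put
$$
N_q=N_{q-1}^{1+\beta},\qquad t_q=T-N_q^{-\beta}\qquad(q\ge1).
$$
Stage $q$ is the interval $[t_q,t_{q+1}]$. Within it we abbreviate
$$
N=N_q,\quad L=N_{q-1},\quad\delta=N^{-\rho},\quad n=\lceil N^{d+\theta}\rceil,\quad\tau=\frac{t_{q+1}-t_q}{n},\quad\alpha=\tau N^{-s-\theta}.
$$
Thus $\frac14N^{-d-\theta-\beta}\le\tau\le N^{-d-\theta}$. Put $\sigma_i=t_q+i\tau$ and $I_i=[\sigma_i,\sigma_i+\tau]$ for $0\le i<n$.

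Let $\mathcal W_q$ be the set of unforced Euler solutions $w$ on $[t_q,T]$ with $w(T)=P_Lw(T)$ and $\|w(T)\|_{H^r}\le\log N$. Since $(T-t_q)\log N$ is small, every such final value defines a solution. By (2.3) and Lemma 3(ii), on $[t_q,T]$ we have
$$
\|w\|_{H^{r+k}}\le C_kL^k\log N,\qquad\|U_w(t,t')f\|_{H^k}\le C_k(\|f\|_{H^k}+L^k\|f\|) \tag{4.2}
$$
for all integers $k\ge0$.

Let $\mathcal H$ be the space of mean-zero divergence-free $L^2$ fields. It is invariant under $U_w$. Put $V_N=P_N\mathcal H$.

### 4.2. The prescribed force

The profiles of the pulses must be chosen before the target is known. The next lemma provides profiles that work for every $w\in\mathcal W_q$.

**Lemma 7.** *If $N_0$ is large, then for each $q$ there are $G_0,\dots,G_{n-1}\in V_N$, with $\|G_i\|_{L^\infty}\le(\log N)^2$, having the following property. Let $w\in\mathcal W_q$, and let $f\in\mathcal H$ satisfy*
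$$
\|f\|\le\delta,\qquad\max_i\|(1-P_N)U_w(\sigma_i,t_q)f\|\le\delta/N. \tag{4.3}
$$
*Then there are $c_i\in\mathbb R^d$ such that*
$$
\sum_i|c_i|\le CN^{d/2-1}\delta,\qquad\Bigl\|f+\sum_iU_w(t_q,\sigma_i)(c_i\cdot\nabla G_i)\Bigr\|\le C\delta/N. \tag{4.4}
$$

*Proof.* **A finite net.** For $w\in\mathcal W_q$ and $g\in\mathcal H$ with $\|g\|\le1$, put $g_i=P_NU_w(t_q,\sigma_i)^*g$. We claim that the set of all such sequences $(g_i)$ has an $N^{-d-2}$-net, in the norm $\max_i\|g_i\|$, of cardinality at most
$$
\exp(CN^{d(1+\beta)}\log N). \tag{4.5}
$$
For a unit vector $\psi\in V_N$, (4.2) gives $\|U_w\psi\|_{H^k}\le C_kN^k$. Hence replacing $g$ by $P_{N^{1+\beta}}g$ changes $g_i$ by at most $C_kN^{-\beta k}$, for any $k$. For $w,w'\in\mathcal W_q$, Duhamel's formula and Lemma 3(ii) give
$$
\|(U_w-U_{w'})\psi\|\le C\sup\|w-w'\|_{H^1}\,\sup\|U_{w'}\psi\|_{C^1}\le CN^{d+3}\|w(T)-w'(T)\|.
$$
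So, up to a negligible error, $(g_i)$ is a Lipschitz function of $(w(T),P_{N^{1+\beta}}g)$, with a constant polynomial in $N$. This pair lies in a ball of radius $O(\log N)$ in dimension $O(N^{d(1+\beta)})$. The claim follows.

**Random profiles.** Let $(e_\nu)$ be a real trigonometric orthonormal basis of $V_N$, with frequencies $k_\nu$. With independent random signs, put
$$
G=N^{1-d/2}\sum_\nu\pm|k_\nu|^{-1}e_\nu.
$$
At each point, $G$ has variance at most $C\log N$. Hoeffding's inequality on a grid of $CN^d$ points, together with Bernstein's inequality, shows that $\|G\|_{L^\infty}\le(\log N)^2$ with probability $1-o(1)$.

For $\psi\in V_N$, let $\langle\nabla G,\psi\rangle\in\mathbb R^d$ have components $\langle\partial_jG,\psi\rangle$. Then
$$
\mathbb E|\langle\nabla G,\psi\rangle|^2=N^{2-d}\|\psi\|^2.
$$
A sum $S$ with independent random signs satisfies $\mathbb ES^4\le3(\mathbb ES^2)^2$. The Paley–Zygmund inequality, applied to the component of largest variance, therefore shows that
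$$
|\langle\nabla G,\psi\rangle|\ge cN^{1-d/2}\|\psi\|,\qquad c=\frac1{2\sqrt d}, \tag{4.6}
$$
with probability at least $3/16$. After conditioning on the $L^\infty$ bound, this probability is at least $1/8$.

Let the $G_i$ be independent with the conditioned law. For a fixed sequence $(g_i)$ in the net, the probability that (4.6) fails for every pair $(G_i,g_i)$ is at most $(7/8)^n$. By (4.5) and $d\beta<\theta$, some choice of the $G_i$ works for the whole net. For this choice and every $(w,g)$, there is an $i$ with
$$
|\langle\nabla G_i,g_i\rangle|\ge cN^{1-d/2}(\|g_i\|-N^{-1}).
$$

**Duality.** For that $i$, write $\langle f,g\rangle=\langle U_w(\sigma_i,t_q)f,U_w(t_q,\sigma_i)^*g\rangle$. By (4.3), its absolute value is at most $C\delta\|g_i\|+C\delta/N$. Hence every unit vector $g\in\mathcal H$ satisfies
$$
|\langle f,g\rangle|\le CN^{d/2-1}\delta\max_i|\langle U_w(t_q,\sigma_i)\nabla G_i,g\rangle|+C\delta/N.
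$$
The right side is the support function of the closed symmetric convex set
$$
\Bigl\{\sum_iU_w(t_q,\sigma_i)(c_i\cdot\nabla G_i)+f':\ \sum_i|c_i|\le CN^{d/2-1}\delta,\ \|f'\|\le C\delta/N\Bigr\}.
$$
By the Hahn–Banach theorem, $-f$ belongs to this set. ∎

Choose $\chi\in C_c^\infty(0,1)$ such that $\phi=\chi^{(K)}$ satisfies $\int\phi^2=1$. In each stage define
$$
h(t,x)=\frac\alpha\tau\,\phi\Bigl(\frac{t-\sigma_i}\tau\Bigr)G_i(x)\qquad(t\in I_i).
$$
Put $h=0$ for $t\le t_1$ and for $t=T$. Then $h$ is smooth for $t<T$, and in stage $q$
$$
\|h\|_{C^s}+\|h\|_{H^s}\le CN^{-\theta}(\log N)^2.
$$
So $h\in C([0,T];C^s\cap H^s)$, and its norm tends to zero as $N_0\to\infty$. We take $N_0$ so large that the solution with $u_0=0$ and $\eta=0$ exists on $[0,T]$. The force is now fixed.

### 4.3. Approximate controllability

To start the iteration we need a form of the known approximate controllability results [AS, N, GHM]. We include a proof that covers all dimensions.

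**Lemma 8.** *Let $0<t_*<T$, $\varepsilon>0$ and $b\in C^\infty_{\rm div}$. There is a piecewise constant $E_*$-valued control steering $u(0)=0$ to a smooth state $u(t_*)$ that has the same mean as $b$ and satisfies $\|u(t_*)-b\|_{H^m}\le\varepsilon$.*

*Proof.* Let $\mathcal S$ be the set of $\xi\in C^\infty_{\rm div}$ with the following property. From any smooth state $a$ at any time before $T$, piecewise constant $E_*$-valued controls can reach, in arbitrarily short time, a smooth state arbitrarily close to $a+\xi$ in any given Sobolev norm. The set $\mathcal S$ is closed under sums and under $C^\infty$ limits. Hence $\mathcal L=\{\xi:\mathbb R\xi\subset\mathcal S\}$ is a closed subspace.

For smooth $\zeta,\xi$, consider on an interval of small length $\epsilon$ the equation
$$
\dot y+B(y,y)+\epsilon^{-1/2}Q(\zeta,y)=h+\epsilon^{-1}\xi.
$$
For large $j$, the energy estimate keeps $y$ bounded in $H^{j+1}$, uniformly for initial values bounded in $H^{j+1}$. The increment of $y$ is therefore $\xi+O(\epsilon^{1/2})$ in $H^j$.

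Taking $\zeta=0$ gives $E_*\subset\mathcal L$. If instead $\xi=-B(\zeta,\zeta)$, then $y+\epsilon^{-1/2}\zeta$ solves the uncontrolled equation. For $\zeta\in\mathcal L$ we can approximately add $\epsilon^{-1/2}\zeta$, wait for time $\epsilon$, and approximately subtract $\epsilon^{-1/2}\zeta$. Thus $-B(\zeta,\zeta)\in\mathcal S$.

Let $E_k$ be the space of divergence-free fields with frequencies $\pm k$. Its elements satisfy $B(\zeta,\zeta)=0$. So $E_k,E_l\subset\mathcal L$ implies $Q(E_k,E_l)\subset\mathcal L$. In complex notation, for $a\perp k$ and $a'\perp l$,
$$
Q(ae^{ik\cdot x},a'e^{il\cdot x})=i\,\Pi\bigl([(a\cdot l)a'+(a'\cdot k)a]e^{i(k+l)\cdot x}\bigr).
$$
Suppose that $k,l$ are not parallel and $|k|\ne|l|$. Let $\perp$ denote rotation by a right angle in their plane. The choice $a=k^\perp$ and $a'\perp k,l$ gives all directions normal to this plane. The choice $a=k^\perp$, $a'=l^\perp$ gives a vector in the plane whose scalar product with $(k+l)^\perp$ is $(k^\perp\cdot l)(|l|^2-|k|^2)\ne0$. Hence $E_{k+l}\subset\mathcal L$.

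Now use induction on the $\ell^1$ length $j\ge3$ of a frequency. A frequency off the coordinate axes is such a sum $k+l$, with $k$ of length $j-1$ and $l$ of length $1$. Frequencies on an axis are then obtained as in $(j,0)=(j-1,1)+(1,-1)$. Thus $\mathcal L=C^\infty_{\rm div}$.

To finish, use zero control until shortly before $t_*$, and then steer close to $b$ in $H^{m+1}$. On the short remaining interval apply the constant force that corrects the mean. This last step changes the state by an arbitrarily small amount in $H^m$. ∎

### 4.4. The iteration

Fix $\hat u\in H^r_{\rm div}$. Constants may now depend on $\hat u$, but not on $q$ or on the large starting index $q_0$. We write $A\lesssim A'$ if $A\le C(\log N)^CA'$.

For $q\ge q_0$, let $w_q\in\mathcal W_q$ be the unforced solution with $w_q(T)=P_{N_{q-1}}\hat u$. These solutions are uniformly bounded in $H^r$ and have the same mean. The energy estimate gives
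$$
\|(w_q-w_{q+1})(t_{q+1})\|\le CL^{-r}. \tag{4.7}
$$
By Lemma 8, we can reach at time $t_{q_0}$ a state with this mean, at $H^m$ distance at most $N_{q_0}^{-\rho}$ from $w_{q_0}(t_{q_0})$.

From then on we use a spatially constant control $\eta=\ddot Y(t)$, where $Y(t)\in\mathbb R^d$ vanishes near every $t_q$. The substitution $u(t,x)=\dot Y(t)+v(t,x-Y(t))$ turns the equation into
$$
\dot v+B(v,v)=h^Y,\qquad h^Y(t,x)=h(t,x+Y(t)).
$$
Translations preserve Sobolev norms, and $T-t_{q_0}$ is small. So (2.3) shows, for every continuous $Y$, that $v$ exists in $C([t_{q_0},T];H^s)$ and satisfies
$$
\sup\|v\|_{H^s}\le C,\qquad\|v(t_q)\|_{H^m}\le CN_{q-1}^m. \tag{4.8}
$$
The mean of $v$ is conserved.

We construct $Y$ stage by stage so that
$$
\|v(t_q)-w_q(t_q)\|\le N_q^{-\rho}. \tag{4.9}
$$
This holds for $q_0$. Assume it for $q$, and write $w=w_q$, $U=U_w$ and $f=v(t_q)-w(t_q)\in\mathcal H$.

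**The control and its cost.** By (4.2), (4.8) and the choice of $m$,
$$
\|(1-P_N)U(\sigma_i,t_q)f\|\le C(L/N)^m\le\delta/N.
$$
Take the vectors $c_i$ from Lemma 7 and set
$$
Y(t)=\frac{c_i}\alpha\,\phi\Bigl(\frac{t-\sigma_i}\tau\Bigr)\qquad(t\in I_i).
$$
Then
$$
\int_{t_q}^{t_{q+1}}|\ddot Y|\,dt\le\frac{C}{\alpha\tau}\sum_i|c_i|\le C\tau^{-2}N^{s+\theta+d/2-1-\rho}\le CN^{2\beta-\theta}\le CN^{-\theta/2}. \tag{4.10}
$$
This is where the value of $\gamma_d$ enters. In particular, $\sum_i|c_i|\le\alpha\tau$ and $|Y|\le C\tau$.

**The linear problem.** Let $e$ solve $\dot e+Q(w,e)=h^Y$ with $e(t_q)=f$.

First consider the unshifted pulses. The Euler equation and (4.2) give $\|\partial_t^jw\|_{H^{r+k}}\lesssim N^{j+k}$. Since $H^r$ is an algebra,
$$
\|\partial_t^KU(t_q,t)G_i\|=\|U(t_q,t)(\partial_t+Q(w,\cdot))^KG_i\|\lesssim N^{K+r}.
$$
Integrate by parts $K$ times, and use $n\alpha\le1$ and $\tau\le N^{-2}$. This gives
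$$
\sum_i\Bigl\|\int_{I_i}U(t_q,t)h\,dt\Bigr\|\lesssim n\alpha\tau^KN^{K+r}\le N^{r-K}\le\delta/N. \tag{4.11}
$$

Next consider the effect of the shift. By construction, $\int_{I_i}Y\cdot\nabla h\,dt=c_i\cdot\nabla G_i$. Taylor's formula and $|Y|\le C\tau$ give
$$
\int_{I_i}\|h^Y-h-Y\cdot\nabla h\|\,dt\lesssim|c_i|N^2\tau.
$$
For $t\in I_i$ we also have $\|(U(t_q,t)-U(t_q,\sigma_i))\nabla G_i\|\lesssim N^2\tau$. Duhamel's formula, (4.4) and (4.11) now yield
$$
\|e(t_{q+1})\|\lesssim\frac\delta N+N^2\tau\sum_i|c_i|\lesssim\frac\delta N+\delta N^{1+d/2}\tau\lesssim\delta N^{-\theta}. \tag{4.12}
$$
The last step uses $1+d/2\le d$.

**The nonlinear error.** Let $H(t)=\int_{t_q}^th$. It vanishes at every $\sigma_i$, and $\|H\|_{L^\infty}\lesssim\alpha$, $\|\nabla H\|_{L^\infty}\lesssim\alpha N$. For $t\in I_i$,
$$
\int_{\sigma_i}^tU(t,t')h\,dt'=H(t)-\int_{\sigma_i}^tU(t,t')Q(w,H)\,dt'.
$$
The completed pulses are controlled by (4.11). Since $\delta\le C\alpha\tau$, we obtain throughout the stage
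$$
\|e-H\|\lesssim\delta+\alpha\tau N+N\sum_i|c_i|\lesssim\alpha\tau N.
$$
Also $\|e-H\|_{H^m}\le CN^m$, by (4.2) and (4.8). Splitting at frequency $N^{1+\beta}$ gives
$$
\|\nabla(e-H)\|_{L^\infty}\lesssim N^{(1+\beta)(1+d/2)}\bigl(\alpha\tau N+N^{-m\beta}\bigr)\lesssim\alpha N,
$$
because $(1+\beta)(1+d/2)\le d+\theta$ and $m\beta\ge4r$. Thus $\|e\|\lesssim\alpha$ and $\|\nabla e\|_{L^\infty}\lesssim\alpha N$. It follows that
$$
\|B(e,e)\|\lesssim\alpha^2N\le N^{1-2s-2d-4\theta}=\delta N^{d/2-s}\le\delta/N.
$$

The field $w+e$ agrees with $v$ at $t_q$ and solves the same equation up to the residual $B(e,e)$. Since $\nabla v$ is bounded, the energy estimate gives $\|v-w-e\|\lesssim\delta/N$. Combining this with (4.7) and (4.12), we get
$$
\|v(t_{q+1})-w_{q+1}(t_{q+1})\|\lesssim N^{-\rho-\theta}+N^{-r/(1+\beta)}.
$$
By (4.1), both exponents are strictly less than $-\rho(1+\beta)$. So (4.9) holds for $q+1$, provided that $q_0$ was chosen large enough. This completes the induction.

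By (4.10), $\eta=\ddot Y$ is integrable up to time $T$. Since $Y$ and $\dot Y$ vanish at every $t_q$, they extend continuously by zero at $T$. Hence $u\in C([0,T];H^s)$. Finally $w_q(t_q)\to\hat u$ in $L^2$, so (4.9) gives $u(T)=v(T)=\hat u$. This proves Theorem 2. ∎
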